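\documentclass{amsart}
\usepackage{amssymb}

\title{Commutative forms of the periodic Hill--Hopkins--Ravenel theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[equation]{Example}
\newtheorem{ques}[equation]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\CP}{\mathbb{CP}^{\infty}}
\newcommand{\MUR}{MU_{\mathbb R}}
\newcommand{\MWR}{MW_{\mathbb R}}
\newcommand{\MUG}{MU^{(\!(G)\!)}}
\newcommand{\BPG}{BP^{(\!(G)\!)}}
\newcommand{\HZ}{H\underline{\Z}_{(2)}}
\DeclareMathOperator{\Spec}{Spec}
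\DeclareMathOperator{\sym}{Sym}

\begin{document}

\maketitle

\section*{Introduction}

In~\cite{HH} Hill and Hopkins determine when inverting an element
preserves the commutativity of an equivariant ring spectrum.  They
needed this for the localization of Real bordism used in the solution
of the Kervaire invariant problem~\cite{HHR}.  That ring is
commutative but very large, and calculations are usually made in
quotients of it which are not known to be commutative.  This paper
shows that after one class is inverted, all of these quotients have
commutative forms.

We work at the prime $2$.  Let $G$ be a cyclic group of order
$2q=2^{n}$, with generator $\gamma$, and let
$\BPG=N_{C_2}^{G}BP_{\mathbb R}$.  By~\cite{HHR,BHSZ} its underlying
homotopy ring is
\[
\pi^{e}_{*}\BPG=\Z_{(2)}[G\cdot t_1,G\cdot t_2,\dots],\qquad
|t_j|=2(2^j-1),
\]
where $G\cdot t$ stands for $t,\gamma t,\dots,\gamma^{q-1}t$, and
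$\gamma^{q}t_j=-t_j$.  Each $t_j$ has a $C_2$-equivariant refinement
$\bar t_j$.  Killing $G\cdot\bar t_j$ for all $j>m$ gives
$\BPG\langle m\rangle$.  Inverting $D=N_{C_2}^G\bar t_m$ then gives a
periodic theory of height $h=qm$, with underlying homotopy
\[
A=\Z_{(2)}[G\cdot t_1,\dots,G\cdot t_{m-1},G\cdot t_m^{\pm1}].
\]

\begin{ques}\label{ques:main}
Can $D^{-1}\BPG\langle m\rangle$ be made into an equivariant
commutative ring, that is, an equivariant $E_\infty$ ring with all
norms?
\end{ques}

\begin{eg}\label{eg:main}
For $G=C_2$ this is the Real Johnson--Wilson theory of Hu and
Kriz~\cite{HK}.  For $G=C_8$ and $m=1$ it is the height $4$ theory
behind~\cite{HHR}.
\end{eg}

As with $BP\langle 2\rangle$ in~\cite{LN}, we allow ourselves to choose
the generators that are killed.  Call a $G$-spectrum \emph{pure} if its
odd slices are contractible and each even slice is the smash product of
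$\HZ$ with a wedge of cells $G_+\wedge_H S^{k\rho_H}$, where $H$ is
non-trivial and $\rho_H$ is its regular representation.

\begin{defin}\label{def:form}
A \emph{form} of $D^{-1}\BPG\langle m\rangle$ is a pure $G$-ring
spectrum $E$ with a homotopy ring map $\BPG\to E$, such that
$\Z_{(2)}[G\cdot t_1,\dots,G\cdot t_m]\to\pi^e_*E$ extends to an
isomorphism $A\cong\pi^e_*E$.
\end{defin}

A form has the same slices as $D^{-1}\BPG\langle m\rangle$.  What may
differ is the image of $t_j$ for $j>m$, which can be any element of $A$
instead of zero.

\begin{thm}\label{thm:main}
For every non-trivial cyclic $2$-group $G$ and every $m\ge1$, there is
a cofree $G$-equivariant commutative ring which is a form of
$D^{-1}\BPG\langle m\rangle$.
\end{thm}

No completion is involved.  We do not assert that the form is
equivalent to the standard quotient, that it comes from a form of the
connective theory, or that its Real orientation is a map of commutative
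rings.  The localization cannot be omitted in general, since
$BP\langle m\rangle$ is not $E_\infty$ for $m\ge4$~\cite{Law2}.

Commutative models were known at low heights, such as $K_{\mathbb R}$
and $tmf_1(3)$ \cite{LN,HM}, and after completion at a point of height
$h$, where one finds Lubin--Tate theory~\cite{HS,BHSZ}.  At general
heights Kitchloo, Lorman and Wilson~\cite{KLW} show that Real
Johnson--Wilson theory is a homotopy commutative ring up to phantom
maps.  Quinn and Zhu~\cite{QZ2} give $\BPG\langle m\rangle$ an action
of the operad coinduced from $E_\sigma$, a structure which does not
include an equivariant multiplication.

Our starting point is that the formula defining the $t_j$ can be read
as the structure equation of a $G$-equivariant display
(\S\ref{sec:display}).  With Lurie's theorem this deals with heights
$2$ and above (\S\ref{sec:high}).  The idea of feeding displays into
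Lurie's theorem is Lawson's~\cite{Law1}, who applied it to
non-equivariant Johnson--Wilson theory at those heights.  At height $1$
the power operation need not preserve the coefficient ring we want.  We
move that ring, equivariantly, until it is preserved
(\S\ref{sec:frob}).  The pieces are then glued as in the construction
of $tmf$ and in~\cite{LN} (\S\ref{sec:glue}).  In \S\ref{sec:norms} the
criterion of~\cite{HH} is used to determine the slices.

\section{An equivariant $2$-divisible group}\label{sec:display}
\numberwithin{equation}{section}

\subsection{Notation}
If $h=1$ then $K_{\mathbb R(2)}$ proves Theorem~\ref{thm:main}, so we
assume $h\ge2$ and put $d=h-1$.  Elements of degree $2k$ are said to
have \emph{weight} $k$, and a subscript on a graded ring denotes the
weight.  Graded rings are completed one weight at a time.  Write
\[
\tau=\gamma^q,\qquad t_{i,j}=\gamma^it_j\quad(i\in\Z),\qquad
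v=t_{0,1}+\dots+t_{q-1,1}.
\]

It is convenient to have a unit of weight $1$.  Let
\[
A'=W(\F_{2^m})\otimes A[w_0,\dots,w_{q-1}]/(w_i^{2^m-1}-t_{i,m}),
\]
with $\gamma w_i=w_{i+1}$ and $w_{i+q}=-w_i$, and put $w=w_0$.  This is
a Galois extension of $\Z_2\otimes A$ with group
$\Lambda=(\F_{2^m}^\times)^q\rtimes\operatorname{Gal}(\F_{2^m}/\F_2)$.
The group $\Gamma=\Lambda\rtimes G$ acts on it, with $\tau$ acting by
$(-1)^k$ in weight $k$.  We have $A'=A'_0[w^{\pm1}]$, and $A'_0$ is
smooth over $\Z_2$ of relative dimension $d$.  Modulo $2$ the element
$v$ is invariant and prime.  So $\Gamma$ acts on
\[
\hat A=(A')^\wedge_{(2,v/w)},\qquad B=A'[1/v]^\wedge_2,\qquad
\hat B=\hat A[1/v]^\wedge_2,
\]
and $\hat A_0/2$, being regular with connected spectrum, is a domain.

\subsection{The formal group}
Setting $t_j=0$ for $j>m$ gives a $2$-typical formal group law $\cF$
over $A$.  By the definition of the $t_j$ in~\cite{BHSZ}, the strict
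isomorphism $\cF\to\gamma\cF$ is
\[
\psi_\gamma(z)=\sum_{0\le j\le m}\!\!{}^{\gamma\cF}\;t_jz^{2^j},
\qquad t_0=1.
\]
Use $\psi_\gamma$ and its conjugates to identify the Cartier modules of
$2$-typical curves of all the $\gamma^i\cF$, and let $c_i$ be the
coordinate curve of $\gamma^i\cF$.  The formula for $\psi_\gamma$
becomes $c_i=\sum_jV^j[t_{i,j}]c_{i+1}$.  The strict isomorphism
$\cF\to\tau\cF$ is the negative of the formal inverse.  Writing $[-1]$
for the Teichm\"uller lift, so that $1+[-1]=V(1)$, this gives
\[
c_{i+q}=-[-1]c_i=c_i-VFc_i.
\]
The curves $f_{i,j}=\sum_{l=j}^mV^{l-j}[t_{i,l}]c_{i+1}$, for
$1\le j\le m$, therefore satisfy
\begin{equation}\label{eq:lin}
f_{i+q,j}=-f_{i,j},\qquad c_{i+1}=[t_{i,m}]^{-1}f_{i,m},
\end{equation}
and
\begin{equation}\label{eq:str}
\begin{aligned}
V^{-1}(c_i-c_{i+1})&=f_{i,1},\\
V^{-1}(f_{i,j}-[t_{i,j}]c_{i+1})&=f_{i,j+1}\qquad(j<m),\\
Fc_i&=f_{i,1}+\dots+f_{i+q-1,1}.
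\end{aligned}
\end{equation}
The last equation shows that $v\equiv v_1$ modulo $2$.

\subsection{The display}
Let $S$ be a ring in which $2$ is nilpotent.  A display
$(P,Q,F,V^{-1})$ over $S$ can be specified by a sum $P=P_0\oplus P_1$
of finite free $W(S)$-modules and a Frobenius-linear map
$F\oplus V^{-1}:P_0\oplus P_1\to P$ taking a basis to a basis.  Here
$Q=V(W(S))P_0\oplus P_1$, and the operators are extended by
$V^{-1}(V(\xi)y)=\xi Fy$ and $F|_Q=2V^{-1}$.

We use the following results of Zink~\cite{Zink} and Lau~\cite{Lau}.
There is a functor from $2$-divisible groups over $S$ to displays,
compatible with base change and duality.  It restricts to an
equivalence between formal $2$-divisible groups and nilpotent displays.
The formal completion of any $2$-divisible group has Lie algebra $P/Q$,
and its Cartier module is generated by $P$, subject to the relations
given by $F$ and $V^{-1}$ (\cite[Theorem~E]{Lau},
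\cite[Proposition~90]{Zink}).

Suppose $S$ is an $A$-algebra.  Let $P$ be the free $W(S)$-module on
symbols $f_{i,j}$ with $0\le i<q$ and $1\le j\le m$.  Define $f_{i,j}$
and $c_i$ for all $i\in\Z$ by~\eqref{eq:lin}; then
$c_{i+q}=-[-1]c_i$.  Let $P_0$ be spanned by $c_0$, and $P_1$ by
\[
c_i-c_{i+1}\quad(0\le i\le q-2),\qquad
f_{i,j}-[t_{i,j}]c_{i+1}\quad(0\le i<q,\ j<m).
\]
These $h$ elements form a basis of $P$, and so do the values assigned
to them by~\eqref{eq:str}.  This defines a display.  Its submodule $Q$
is the kernel of the map $\ell:P\to S$ sending $f_{i,j}$ to $t_{i,j}$.

\begin{lem}\label{lem:shift}
In this display the equations~\eqref{eq:str} hold for all $i\in\Z$.
\end{lem}

\begin{proof}
Since $c_0-c_q=V(1)c_0$, we have
$V^{-1}(c_0-c_q)=Fc_0=\sum_{i=0}^{q-1}f_{i,1}$.  This gives the first
equation for $i=q-1$.  Replacing $i$ by $i+q$ changes the sign of both
sides of the first two equations, because $F(-[-1])=-1$.  The third
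follows from $Fc_{i+1}=Fc_i-2f_{i,1}$.
\end{proof}

\begin{prop}\label{prop:bt}
There is a $\Gamma$-equivariant $2$-divisible group $\G$ over
$\hat A_0$, of height $h$ and dimension $1$, on which $\tau$ acts by
$-1$.  Its formal completion is equivariantly isomorphic to the formal
group of $\cF$.
\end{prop}

\begin{proof}
Modulo $2$ and $V(W(S))$, the operator $F$ kills $Q$, and
$\ell(Fc_0)=v$.  So the dual display is nilpotent when $v$ is nilpotent
in $S$.  In that case $P$ is, functorially, the display of a
$2$-divisible group with formal dual.  Sending the symbols $f_{i,j}$ to
the curves of the same name maps the formal completion of this group to
$\cF$.  The map is an isomorphism on Lie algebras, hence an isomorphism.

By Lemma~\ref{lem:shift} the shift $f_{i,j}\mapsto f_{i+1,j}$ makes the
construction $G$-equivariant.  It is also equivariant for the grading:
rescaling $t_{i,j}$ by $\lambda^{2^j-1}$ is covered by
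$f_{i,j}\mapsto[\lambda^{2^j}]f_{i,j}$.  Both structures agree with
those on the Cartier module.  So after base change to $A'$ the group
descends, $\Gamma$-equivariantly, to each $A'_0/(2,v/w)^k$, and in the
limit to $\hat A_0$.  Finally $\tau$ acts on the $f_{i,j}$ by $-1$,
while $\lambda=-1$ fixes them.
\end{proof}

\subsection{Deformations}
The next result is an instance of Lawson's criterion~\cite[\S4]{Law1}.
In our basis it has a short proof.

\begin{prop}\label{prop:versal}
At every point of $\Spec A'_0/(2,v/w)$ with values in a perfect field
$k$, the group $\G$ identifies the tangent space of $\Spec A'_0/2$ with
the space of first order deformations of its fiber.
\end{prop}

\begin{proof}
Both spaces have dimension $h-1$.  Let $t\in k^h$ have coordinates
$t_{i,j}$.  All the $t_j$ have odd weight, so the tangent space is
$k^h/kt$.  We must show that if $t+\epsilon\dot t$ gives a trivial
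deformation then $\dot t\in kt$.

A display has a natural linear map $V^\sharp:P\to W(S)\otimes_FP$, with
$V^\sharp(V^{-1}y)=1\otimes y$ and $V^\sharp(Fy)=2\otimes y$.
By~\eqref{eq:str} its matrix in the basis $f_{i,j}$ depends only on the
squares of the $t_{i,j}$.  So it is the same at $t$ and at
$t+\epsilon\dot t$.  A trivialization has matrix $1+X$, where $X$ has
entries in $W(\epsilon k)$.  The Frobenius kills $W(\epsilon k)$, so
compatibility with $V^\sharp$ says that $V^\sharp X=0$.  Over $k$, the
kernel of $V^\sharp$ is the line spanned by $Fc_0$, on which $\ell$
takes the value $v=0$.  Hence $\ell\circ(1+X)=\ell$.  A trivialization
preserves $Q$, so the functionals $\ell$ at $t$ and at
$t+\epsilon\dot t$ are proportional.
\end{proof}

Thus the completion of $\hat A_0$ at any maximal ideal is the universal
deformation ring of the fiber of $\G$.  In particular $\cF$ is
Landweber exact over $\hat A$, of height at most $h$.  Height $h$ is
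attained at the point in characteristic $2$ where all $w_i=1$ and
$t_{i,j}=0$ for $j<m$ (compare~\cite{BHSZ}).  Indeed, there
$\psi_\gamma=1+\mathrm{Frob}^m$ and $\psi_\gamma^q=-1$, so
$\mathrm{Frob}^{qm}$ is $2$ times a unit.

\section{Heights two and above}\label{sec:high}

\subsection{The ring spectrum}
Until \S\ref{sec:norms}, group actions on spectra are Borel actions.
We use Lurie's theorem in the following form
\cite[Theorems~3.4.1 and~6.0.3]{Lur}.  Let $R_0$ be a Noetherian
$\F_2$-algebra with finite Frobenius, and let $\G_0$ be a
one-dimensional $2$-divisible group over $R_0$.  Suppose that no
non-zero tangent vector of $\Spec R_0$ gives a trivial deformation.
Then $\G_0$ has a universal deformation $\mathbf G$ over a connective
$E_\infty$ ring $R^{un}$, and $\pi_0R^{un}$ is the classical universal
deformation ring, which is Noetherian and complete along $R_0$.  The
$R^{un}$-algebra classifying orientations of the formal group
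$\hat{\mathbf G}$ is even, has $\pi_{2k}=\omega^{k}$, and has the
classical formal group underlying $\hat{\mathbf G}$ as its Quillen
formal group.  All this is functorial in $(R_0,\G_0)$.

By Proposition~\ref{prop:versal} we may take $R_0=A'_0/(2,v/w)$.  The
map $\pi_0R^{un}\to\hat A_0$ classifying $\G$ is an isomorphism after
completion at each maximal ideal.  Both rings are Noetherian and
complete along $R_0$, so it is an isomorphism.  We obtain an $E_\infty$
ring $\hat E$ with an action of $\Gamma$, whose homotopy ring is
$\hat A$ and whose formal group is that of $\cF$, equivariantly.  Put
\[
L=L_{K(1)}\hat E,\qquad\text{so that}\quad\pi_*L=\hat B.
\]

\subsection{The Real structure}
Write $\rho=1+\sigma$ for the regular representation of
$C_2=\langle\tau\rangle$, and $I_k=(2,v_1,\dots,v_{k-1})$.  Let $X$ be
an even, Landweber exact $E_\infty$ ring of bounded height, with an
action of $C_2$ which is $(-1)^k$ on $\pi_{2k}$.  Its $RO(C_2)$-graded
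homotopy fixed point spectral sequence has
\[
E_2=\overline{\pi_{2*}X}\,[u_{2\sigma}^{\pm1},a_\sigma]/(2a_\sigma),
\]
where $\bar x$ has degree $k\rho$ for $x\in\pi_{2k}X$.  Following
Meier~\cite{Me}, call $X$ \emph{regular} if every $\bar x$ is a
permanent cycle and the differentials are generated by
\[
d_{2^{k+1}-1}\bigl(u_{2\sigma}^{2^{k-1}}\bigr)
=a_\sigma^{2^{k+1}-1}\bar v_k,\qquad k\ge1.
\]
These differentials hold whenever $X$ is Real oriented~\cite{HK}.
Running them shows that a regular $X$ is \emph{strongly even}:
$\pi^{C_2}_{k\rho-1}X=0$, and $\pi^{C_2}_{k\rho}X\to\pi_{2k}X$ is
bijective.  For $2^k\le r<2^{k+1}$ the targets of $d_r$ are
homogeneous pieces of $\pi_*X/I_k$.  Consequently, by induction on $r$,
if $X'\to X$ is injective on $\pi_*/I_k$ for all $k$ and $X$ is
regular, then so is $X'$ (compare~\cite[Proposition~6.5]{Me}).

\begin{prop}\label{prop:regular}
The rings $\hat E$ and $L$ are regular.
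\end{prop}

\begin{proof}
The action of $C_2$ on $\G_0$ by $-1$ lifts to the action on
$\mathbf G$ by $-1$.  By universality $C_2$ acts trivially on $R^{un}$,
and acts on $\hat E$ through its action on $\mathbf G$.  The universal
orientation is thus an equivariant map of $\Z$-modules
\[
\Sigma^2\Z\otimes\mathrm{sign}\to\hat{\mathbf G}(\hat E),
\]
where $C_2$ now acts on the target only through $\hat E$.  The source
is $\Z\wedge S^\rho$, whose zeroth space is $\CP$ with complex
conjugation.  Composing with a coordinate on $\hat{\mathbf G}$, defined
over $R^{un}$, gives a pointed equivariant map
$\CP\to\Omega^\infty\hat E$.  Its restriction to $S^\rho$ refines the
Bott element, which is a unit.  So $\hat E$ is Real oriented, and a
unit of weight $1$ is a permanent cycle.  The elements of weight $0$
are permanent cycles because they come from $R^{un}$.  This proves that
$\hat E$ is regular.

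Since $\hat B/2=(\hat A/2)[1/v]$, the Leibniz rule determines $d_3$ for
$L$ from $d_3$ for $\hat E$.  The $E_4$-term then vanishes in
filtration $3$ and above.
\end{proof}

\subsection{The Frobenius lift}
As $L$ is a $K(1)$-local $E_\infty$ ring, $\hat B_0$ carries a
$\Gamma$-equivariant ring endomorphism
$\varphi(x)=x^2+2\theta(x)$~\cite{Ho}.  Let $\Omega$ be the
$2$-completed module of differentials of $\hat B_0$, which is
projective of rank $d$.  Following Mochizuki~\cite{Mo}, a Frobenius
lift is \emph{ordinary} if $\frac12d\varphi:\varphi^*\Omega\to\Omega$
is an isomorphism.

\begin{prop}\label{prop:ordinary}
The lift $\varphi$ is ordinary.
\end{prop}

\begin{proof}
Let $\langle2\rangle(z)=[2](z)/z$.  Over
$\hat A_0[[z]]/\langle2\rangle(z)$ the point $z$ generates a subgroup
$\mathbb H\subset\G$ of order $2$.  The quotient $\G/\mathbb H$ deforms
the Frobenius twist of $\G_0$, so it is classified by a map out of
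$\hat A_0$.  Composing with the map to
$\hat B_0[[z]]/\langle2\rangle(z)=\hat B_0$ gives
$\varphi':\hat A_0\to\hat B_0$, with $\varphi'^*\G=\G/\mathbb H$.

The restriction of $\varphi$ to $\hat A_0$ is obtained in the same way
from the total power operation
$\hat E^0\to\hat E^0(BC_2)/\text{transfer}$.  Now $\hat E$ maps to the
Lubin--Tate spectrum $E_h$ of a point of height $h$.  For $E_h$ the
total power operation classifies $\G/\mathbb H$, by Ando's
theorem~\cite{AHS}.  The map $\hat B_0\to\pi_0L_{K(1)}E_h$ is injective
because $\hat A_0/2$ is a Noetherian domain.  Hence $\varphi$ extends
$\varphi'$, and over $\hat B_0$ there is an isogeny
$f:\G\to\varphi^*\G$ whose kernel is of multiplicative type and has
order $2$.

It follows that $f^*:\omega_{\varphi^*\G}\to\omega_{\G}$ is twice an
isomorphism, while
$(f^\vee)^*:\omega_{\G^\vee}\to\omega_{\varphi^*\G^\vee}$ is an
isomorphism.  The Kodaira--Spencer map~\cite{Il}
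\[
\kappa:\omega_\G\otimes\omega_{\G^\vee}\to\Omega
\]
is an isomorphism, already over $\hat A_0$, by
Proposition~\ref{prop:versal} and Nakayama's lemma.  Since $f$ induces
a horizontal map of Dieudonn\'e crystals,
\[
\kappa(f^*\alpha\otimes\beta)
=d\varphi\bigl((\varphi^*\kappa)(\alpha\otimes(f^\vee)^*\beta)\bigr).
\]
So $d\varphi$ is twice an isomorphism.
\end{proof}

The $2$-completion of $A'$ is the pullback of
$\hat A\to\hat B\leftarrow B$.  We would like to realize $B$ by an
$E_\infty$ ring mapping to $L$, but there is no reason for $\varphi$ to
preserve $B_0$.  This leads to

\begin{ques}\label{ques:move}
Can $B$ be moved inside $\hat B$, equivariantly and without moving
$\hat A$, to a subring preserved by the power operation?
\end{ques}

\section{Algebraization of Frobenius lifts}\label{sec:frob}

\subsection{Invariant coordinates}
The action of $\Gamma/C_2$ on $A'_0$ is wildly ramified when
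$|G|>2$.  However, modulo $2$ the ramification is confined to $v=0$.
We can therefore work with the finitely generated $\Z_2$-algebra
$O=(A'_0)^\Gamma$.

\begin{lem}\label{lem:coord}
There is an element $u\in O$, congruent modulo $2$ in $A'_0$ to a unit
times a positive power of $v/w$, such that $A'_0[1/u]$ is a
$\Gamma/C_2$-Galois extension of $O[1/u]$, and $O[1/u]$ is \'etale over
a polynomial ring $\Z_2[x_1,\dots,x_d]$.
\end{lem}

\begin{proof}
We have $B_0/2\cong A'/(2,v-1)$, which is $\Lambda$-Galois over
$A/(2,v-1)$.  On the latter $G/C_2$ acts by permuting the variables.
It acts freely, since a point fixed by the subgroup of order $2$ has
$v=0$.

Let $g$ generate a cyclic group of order $q$, and form the elements
$T_j=\sum_{i}t_{i,j}g^i$ and $T_1^{(2)}=\sum_it_{i,1}^2g^i$ of its
group algebra over $A/(2,v-1)$.  The element $T_1$ has augmentation
$1$, so it is a unit.  The generator $\gamma$ multiplies each of these
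elements by $g^{-1}$.  Hence the coefficients of $T_j/T_1$ for $j\ge2$,
together with $q-1$ of the coefficients of $T_1^{(2)}/T_1$, are $d$
invariant functions.  They are \'etale coordinates, because
$T_1\mapsto T_1^{(2)}/T_1$ is the Lang isogeny of the smooth group of
units of augmentation~$1$.

Let $u_0$ be the product of the conjugates of $v/w$.  The action on
$\Spec A'_0[1/u_0]$ is free near $2=0$, so our coordinates lift to
$x_i\in O[1/u_0]$.  The locus in $\Spec O[1/u_0]$ where either
conclusion fails is closed and disjoint from $2=0$.  It therefore lies
in the zero set of some $u_0^N+2a$ with $a\in O$.  Take
$u=u_0(u_0^N+2a)$.
\end{proof}

Let $\hat O$ be the $(2,u)$-adic completion of $O$, and put
\[
R=O[1/u]^\wedge_2=B_0^\Gamma,\qquad
\hat R=\hat O[1/u]^\wedge_2=\hat B_0^\Gamma.
\]
The sequence $(2,u)$ is regular on $\hat O$, and for every $N$
\begin{equation}\label{eq:dense}
\hat R=R+u^N\hat O+2\hat R.
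\end{equation}
The lift $\varphi$ restricts to an ordinary lift on $\hat R$.

\subsection{Substitutions}
Write $\partial^{[\alpha]}$ for the divided partial derivatives with
respect to $x=(x_1,\dots,x_d)$.  The following is a form of
Eisenstein's theorem on algebraic power series.

\begin{lem}\label{lem:eis}
Let $k$ be $\Z_2$ or a quotient of it, $\cO$ a finitely generated
$k$-algebra, and $u\in\cO$ a non-zero-divisor with $\cO[1/u]$ \'etale
over $k[x]$.  There is a constant $c$ such that
$\partial^{[\alpha]}(u^N\cO)\subset u^{N-c|\alpha|}\cO$ for all
$\alpha$ and all $N\in\Z$.
\end{lem}

\begin{proof}
Let $\Theta=\sum z^\alpha\partial^{[\alpha]}$ be the Taylor
homomorphism.  Present $\cO[1/u]$ over $k[x]$ by generators $y$ and
equally many relations, with invertible Jacobian.  Then
$\eta=\Theta(y)-y$ satisfies a polynomial equation $\eta=\Phi(z,\eta)$
over $\cO[1/u]$, in which each monomial either involves $z$ or is at
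least quadratic in $\eta$.  Substituting $\eta=u^a\eta'$ and
$z=u^cz'$, with $c\gg a\gg0$, gives an equation over $\cO$.  Solving it
by iteration shows that $\eta'\in(z')\cO[[z']]$.  Taking $a$ and $c$
large, we get $\Theta(f)-f\in u\cdot(z')\cO[[z']]$ for $f=u$ and for a
finite set of generators $f$ of $\cO$.  Hence
$\Theta(u^N\cO)\subset u^N\cO[[z']]$.
\end{proof}

Apply this to $O$.  For $N>c$ and $\varepsilon\in(u^N\hat O)^d$, the
series
\[
\chi_\varepsilon=\sum_\alpha\varepsilon^\alpha\partial^{[\alpha]}
\]
defines a ring endomorphism of $\hat O$ and of $\hat R$ with
$\chi_\varepsilon(x)=x+\varepsilon$.  The operator $\chi_\varepsilon-1$
raises $u$-adic order by at least $N-c$, so $\chi_\varepsilon$ is an
automorphism.  We call it a \emph{substitution of order $N$}.

The key point is that conjugation by substitutions produces every
sufficiently small change in an ordinary lift.

\begin{lem}\label{lem:newton}
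Let $\varphi(y)=y^2+2\theta(y)$ be any ordinary Frobenius lift on
$\hat R$, and fix $k\ge1$ and $N$.  There is an $N'$ such that for each
$\eta\in(u^{N'}\hat O)^d$ some substitution $\chi$ of order $N$
satisfies
\[
\chi^{-1}\theta\chi(x)\equiv\theta(x)+\eta\pmod{2^k}.
\]
\end{lem}

\begin{proof}
Say that an element has \emph{order} $\ge r$ if it lies in
$u^r\hat O+2^k\hat R$.  Below, $C$ is a sufficiently large constant
depending only on $\varphi$ and $k$.

We have $\varphi(y^{2^k})\equiv y^{2^{k+1}}$ modulo $2^{k+1}$, and
$\hat O/2^{k+1}$ is finite over the subring generated by the $2^k$-th
powers.  Therefore
$\varphi(u^r\hat O)\subset u^{2r-C}\hat O+2^{k+1}\hat R$ for all
$r\ge0$.  Since $(2,u)$ is regular, it follows that
\begin{equation}\label{eq:quad}
\theta(\delta)\text{ has order }\ge2r-C
\quad\text{for }\delta\in u^r\hat O.
\end{equation}
By hypothesis the matrix
\[
J=\tfrac12\bigl(\partial_j\varphi(x_i)\bigr)
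=\operatorname{diag}(x_i)+\bigl(\partial_j\theta(x_i)\bigr)
\]
is invertible.  The entries of $J^{-1}$ have order $\ge-C$.

We may suppose $N>2C$.  Take $N'=N+C$.  We seek a zero modulo $2^k$ of
\[
\mathcal E(\varepsilon)
=\theta(x+\varepsilon)-\chi_\varepsilon(\theta(x)+\eta).
\]
Let $\varepsilon\in(u^N\hat O)^d$ and $\delta\in(u^r\hat O)^d$, with
$r\ge N$.  The identity $\theta(a+b)=\theta(a)+\theta(b)-ab$, together
with~\eqref{eq:quad} and Lemma~\ref{lem:eis}, gives
\[
\mathcal E(\varepsilon+\delta)=\mathcal E(\varepsilon)-J\delta
+(\text{terms of order}\ge r+N-C).
\]
If $\mathcal E(\varepsilon)$ has order $\ge r+C$, choose
$\delta\in(u^r\hat O)^d$ with
$J\delta\equiv\mathcal E(\varepsilon)$ modulo $2^k$.  Then
$\mathcal E(\varepsilon+\delta)$ has order $\ge r+1+C$.  Since
$\mathcal E(0)=-\eta$, we can start with $\varepsilon=0$ and $r=N$.
The corrections converge to the required zero.
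\end{proof}

\begin{prop}\label{prop:alg}
For every $N>c$ there are substitutions $\chi_k$ of order $N+k$ such
that the automorphism $\chi=\chi_0\chi_1\chi_2\cdots$ of $\hat R$
carries $R$ to a subring preserved by $\varphi$.
\end{prop}

\begin{proof}
Put $\theta_0=\theta$ and $\theta_{k+1}=\chi_k^{-1}\theta_k\chi_k$.
Each $\theta_k$ belongs to an ordinary lift.  We choose the $\chi_k$ so
that
\[
\theta_k(x)\in(R+2^k\hat R)^d,\qquad
\theta_{k+1}(x)\equiv\theta_k(x)\pmod{2^k}.
\]
Given $\theta_k$, equation~\eqref{eq:dense} provides
$\eta\in(2^ku^{N'}\hat O)^d$, with $N'$ as large as we please, such
that $\theta_k(x)+\eta\in(R+2^{k+1}\hat R)^d$.  Lemma~\ref{lem:newton},
applied modulo $2^{k+1}$, then provides $\chi_k$.

The product converges $u$-adically to an automorphism.
By~\eqref{eq:quad}, $\theta$ is $u$-adically continuous modulo each
power of $2$.  Hence $\chi^{-1}\theta\chi(x)\equiv\theta_k(x)$ modulo
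$2^k$ for every $k$, and so $\chi^{-1}\varphi\chi(x)\in R^d$.  By
\'etaleness there is a Frobenius lift on $R$ with the same values on
$x$, and it agrees with $\chi^{-1}\varphi\chi$ as a map $R\to\hat R$.
\end{proof}

\subsection{The Igusa tower}
We must move the formal group along with the ring.  Let $Y$ be the
$2$-complete $B_0$-algebra classifying isomorphisms from $\hat\G_m$ to
the formal group of $\cF$.  It is a pro-\'etale $\Z_2^\times$-torsor.
Write $Y_k$ for its invariants under $1+2^k\Z_2$, and $\hat Y$,
$\hat Y_k$ for the completed base changes to $\hat R$.  If $K_*$
denotes completed $2$-adic $K$-homology and $\beta$ the Bott class,
then
\[
K_*L=\hat Y[\beta^{\pm1}],\qquad
\hat B=\hat Y[\beta^{\pm1}]^{\Z_2^\times}.
\]
The element $(\tau,-1)$ acts trivially on $Y$.  So, with $U=1+4\Z_2$,
the ring $Y$ is a torsor over $R$ for
\[
\Delta=(\Gamma\times\Z_2^\times)/\langle(\tau,-1)\rangle
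\cong\Gamma\times U.
\]
Put $M=2^m$.  The following answers Question~\ref{ques:move}.

\begin{prop}\label{prop:tower}
There are a $\varphi$-stable subring $R'=\chi(R)$ of $\hat R$ and a
$\varphi$-stable $\Delta$-torsor $Y'\subset\hat Y$ over $R'$ with the
following properties.  The automorphism $\chi$ extends
$\Delta$-equivariantly to $\hat Y_M$, with $\chi(Y_M)=Y'_M$.  The
induced automorphism of
\[
\hat B/2^M=\bigl((\hat Y_M/2^M)[\beta^{\pm1}]\bigr)^{\Z_2^\times}
\]
carries $\hat A/2^M$ onto itself.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:eis} to a finite $O$-subalgebra $\cO$ of $Y_M/2^M$
with $\cO[1/u]=Y_M/2^M$.  If $N$ is large in
Proposition~\ref{prop:alg}, then the series $\chi_k$ and their product
converge on $\hat Y_M/2^M$.  They commute with $\Delta$, which fixes
$\hat R$.  By \'etaleness the resulting automorphism lifts uniquely to
an extension of $\chi$ to $\hat Y_M$.  On $\hat Y_M/2^M$ the operators
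$\chi^{\pm1}-1$ raise $u$-adic order by $N$ minus a constant.  So by
the Artin--Rees lemma, for $N$ large they preserve $\hat A_k/2^M$ for
$k=0,\pm1$.  These groups generate $\hat A/2^M$.

Put $Y'_M=\chi(Y_M)$.  Each further stage of the tower is obtained by
lifting a torsor along a central extension by $\Z/2$.  Such a lift
exists over $R'$, since Artin--Schreier theory gives
$H^2_{\text{\'et}}(R'/2;\Z/2)=0$.  It can be adjusted to agree with the
given lift over $\hat R$, because
\[
H^1_{\text{\'et}}(R'/2;\Z/2)\to H^1_{\text{\'et}}(\hat R/2;\Z/2)
\]
is onto.  Indeed, it suffices to see this with $R$ in place of $R'$.
There it follows from~\eqref{eq:dense}, since every $a\in u\hat O/2$ is
$y^2-y$ for $y=\sum a^{2^i}$.  Finally $\varphi$ preserves $Y'$ because
Frobenius lifts extend uniquely along \'etale maps.
\end{proof}

Put $B'=Y'[\beta^{\pm1}]^{\Z_2^\times}\subset\hat B$.  By descent
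$B'/2^M=\chi(B/2^M)$.

\section{Heights one and zero}\label{sec:glue}

\subsection{The $K(1)$-local piece}
In this subsection spectra are $K(1)$-localized and rings are
$2$-completed.  We write $\Z_2\{y\}=\Z_2[y,\theta y,\theta^2y,\dots]$
for the free $\theta$-algebra.

We need two calculations of McClure and Hopkins~\cite{Ho}; see
also~\cite{CV}.  The free $E_\infty$ ring $\sym\{y\}$ on a class of
degree $0$ has $K$-homology $K_*\otimes\Z_2\{y\}$.  The $E_\infty$ cone
$T_\zeta$ on the generator $\zeta\in\pi_{-1}S^0$ has $K$-homology
$K_*\otimes\Z_2\{b\}$, with $\psi^5b=b+1$ and $\psi^{-1}b=b$.  Moreover
$f=\varphi(b)-b$ comes from $\pi_0T_\zeta$, and $\Z_2\{b\}$ is a
$U$-torsor over $\Z_2\{f\}$.  We also use \'etale
rigidity~\cite[\S7.5]{HA}: an \'etale extension of $\pi_0$ of an
$E_\infty$ ring is realized by an algebra, and the space of maps out of
that algebra is the set of maps on $\pi_0$.

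\begin{prop}\label{prop:k1}
There are a $K(1)$-local $E_\infty$ ring $L'$ with an action of
$\Gamma$ and an equivariant $E_\infty$ map $L'\to L$ inducing the
inclusion $B'\subset\hat B$.
\end{prop}

\begin{proof}
We first realize $Z=(Y')^\Gamma$, which is a $U$-torsor over $R'$.  The
groups $\pi_iL^{hC_2}$ are semilinear modules over the Galois extension
$\hat B_0$ of $\hat R$, so they have no higher $\Gamma/C_2$-cohomology.
With Proposition~\ref{prop:regular} this gives
\[
\pi_0L^{h\Gamma}=\hat R,\qquad\pi_{-1}L^{h\Gamma}=0.
\]
So there is a map $T_\zeta\to L^{h\Gamma}$.  By changing the
null-homotopy of $\zeta$ we can change the image of $b$ by any element
of $\hat R$.  As $Z$ is a torsor, it contains an element $b_0$ with
$\psi^5b_0=b_0+1$, and we arrange that $b\mapsto b_0$.  Extend to
\[
T_\zeta\wedge\sym\{y_1,\dots,y_d\}\to L^{h\Gamma},\qquad
y_i\mapsto\chi(x_i).
\]
The ring $R'$ is the completion of an \'etale $\Z_2[y]$-algebra.  Let
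$X$ be the corresponding extension of the source.  The map extends to
$X$, and $K_0X$ is a $U$-torsor over
\[
S=R'\otimes_{\Z_2[y]}\Z_2\{f,y\},
\]
a ring which lifts to $\pi_0X$.

The images in $\hat R$ of $f$ and $\theta y_i$ are
$a_0=\varphi(b_0)-b_0$ and $a_i=\theta\chi(x_i)$, and these lie in
$R'$.  Regarding them as elements of $R'\subset S$, put
\[
r_0=f-a_0,\qquad r_i=\theta y_i-a_i.
\]
By \'etaleness, the operation $\theta^k$ of $S$ carries $R'$ into
$R'[\theta y,\dots,\theta^ky]$.  So the $\theta^kr_i$ are obtained from
the $\theta^kf$ and $\theta^{k+1}y_i$ by a triangular change of
variables, and $S=R'\otimes\Z_2\{r\}$.  The $r_i$ vanish in
$\pi_0L^{h\Gamma}$, so the $E_\infty$ quotient
\[
T=X\wedge_{\sym\{r_0,\dots,r_d\}}S^0
\]
maps to $L^{h\Gamma}$.  By flatness $K_*T$ is even and $K_0T$ is a
$U$-torsor over $R'$.  Its image in $\hat Y$ lies in $Z$, since $Z$ is
stable under $\theta$.  A map of torsors is an isomorphism, so
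$K_0T=Z$.

It follows that $\pi_0(T\wedge K^{hU})=R'$.  Let $T'$ be the finite
\'etale algebra over $T\wedge K^{hU}$ with $\pi_0T'=(Y')^U$.  By
rigidity $\Gamma\times\{\pm1\}$ acts on $T'$, over the action of
$\{\pm1\}$ on $K^{hU}$, and there is an equivariant map
$T'\to L\wedge K^{hU}$.  Now $K^{hU}$ is a faithful $\{\pm1\}$-Galois
extension of the sphere.  Hence $L'=(T')^{h\{\pm1\}}$ maps to $L$, and
$L'\wedge K^{hU}=T'$.  Therefore
\[
K_*L'=(Z\otimes_{R'}(Y')^U)[\beta^{\pm1}]=Y'[\beta^{\pm1}].
\]
Since $Y'$ is a $\Z_2^\times$-torsor, this has no higher continuous
cohomology, and $\pi_*L'=B'$.
\end{proof}

\subsection{Gluing}

\begin{prop}\label{prop:borel}
There is a regular $E_\infty$ ring $E$ with an action of $G$ and an
equivariant isomorphism $\pi_*E\cong A$.  It has a $2$-typical
orientation for which the associated equivariant map
$\pi^e_*\BPG\to A$ sends $t_j$ to $t_j$ for $j\le m$.
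\end{prop}

\begin{proof}
Let $E'=\hat E\times_LL'$.  The sequence
\[
0\to A'/2^M\to\hat A/2^M\oplus B/2^M\to\hat B/2^M\to0
\]
is exact.  Apply $\chi$ and Proposition~\ref{prop:tower}.  The groups
$\hat A$, $B'$ and $\hat B$ are $2$-complete and torsion free, so
$\hat A\oplus B'\to\hat B$ is onto, $\pi_*E'=\hat A\cap B'$, and
\[
\chi:A'/2^M\to\pi_*E'/2^M
\]
is a $\Gamma$-equivariant isomorphism of graded rings.  The ring
$\pi_0E'$ contains an element of $\Lambda$-trace one.  Hence
$E''=(E')^{h\Lambda}$ has homotopy $(\pi_*E')^\Lambda$, which reduces
modulo $2^M$ to $\chi(A/2^M)$.  Lift the $\chi(t_j)$, $j\le m$,
arbitrarily to $\pi_*E''$.  Since $\tau$ acts by $-1$ in odd weight,
the lifts define an equivariant ring map $A\to\pi_*E''$.  It is an
isomorphism modulo $2$, so it identifies $\pi_*E''$ with $A^\wedge_2$.

Let $E_\Q$ be obtained from the free rational $E_\infty$ ring on the
graded representation of $G$ spanned by the $t_{i,j}$, by inverting
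the $t_{i,m}$.  Rational representations are semisimple, so there is an
equivariant $E_\infty$ map $E_\Q\to E''\otimes\Q$ inducing
$A\otimes\Q\to A^\wedge_2\otimes\Q$.  The pullback $E$ of this map
along $E''\to E''\otimes\Q$ has $\pi_*E=A$.

Let $\cF'$ be the formal group law of an orientation of $E$.  We claim
that the series $\exp_{\cF'}\circ\log_\cF$ has coefficients in $A$
through degree $2^m$.  Our identification of $\pi_*E''$ extends by
\'etaleness to isomorphisms $B\cong B'$ and $Y_M\cong Y'_M$ which agree
with $\chi$ modulo $2^M$.  The ring $S=Y\hat\otimes_{Y_M}Y'$ is torsion
free, and faithfully flat over $B_0$ modulo $2$, so the claim may be
checked over $S$.  There both formal groups are identified with
$\hat\G_m$.  The derivatives of the two identifications agree modulo
$2^M$, by the definition of $\chi$ on $B/2^M$.  So up to composition
with integral isomorphisms our series is $(1+z)^\lambda-1$, with
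$\lambda\in1+2^MS$.  For $i\le2^m$ the $2$-adic valuation of $i!$ is
less than $M$, so $\binom\lambda i\in S$.  This proves the claim.

Change the orientation by the truncated series, and make it
$2$-typical.  Then $\log_{\cF'}$ and $\log_\cF$ agree through degree
$2^m$, and so do the strict isomorphisms $\cF'\to\gamma\cF'$ and
$\cF\to\gamma\cF$.  Thus $t_j\mapsto t_j$ for $j\le m$.

Modulo $2$, the map $\pi_*E\to\pi_*\hat E$ is the inclusion
$A/2\to\hat A/2$ followed by $\chi$.  It is injective, and it is
faithfully flat modulo $v_1$.  So $E$ is Landweber exact of height at
most $h$, and the map is injective modulo every $I_k$.  Regularity now
descends from $\hat E$.
\end{proof}

\section{Norms and slices}\label{sec:norms}

Replace $E$ by the cofree $G$-spectrum $F(EG_+,E)$.  This is an
equivariant commutative ring~\cite[Theorem~2.4]{HM}.  Its restriction
to $C_2$ is strongly even, so the orientation of
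Proposition~\ref{prop:borel} refines to a Real
orientation~\cite[\S3]{HM}.  Taking norms gives a homotopy ring map
$\BPG\to E$ with the effect on $\pi^e_*$ required by
Definition~\ref{def:form}.  We have reduced Question~\ref{ques:main} to

\begin{ques}
Is $E$ pure?
\end{ques}

\subsection{A commutative orientation}
To present $E$ as a quotient we need a map of commutative rings.  For
this we enlarge $\MUR$, following Hahn--Raksit--Wilson~\cite{HRW} and
Quinn--Zhu~\cite{QZ1}.  Let $\cW=\Omega^\infty(S^\rho\wedge\MUR)$.  The
Real orientation of $K$-theory gives an equivariant infinite loop map
$\cW\to BU_{\mathbb R}$, whose restriction to $\CP=\MUR(1)$ classifies
the reduced tautological bundle.  The Thom spectrum $\MWR$ is thus a
Real oriented commutative ring.

\begin{lem}\label{lem:mw}
There is a map of $C_2$-equivariant commutative rings $\MWR\to E$
preserving the Real orientations.  The ring $\pi^e_*\MWR$ is polynomial
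over $\pi_*MU$ on classes $y_i$, and there is an equivalence of
$C_2$-spectra $\MUR\wedge S^0[\bar y_1,\bar y_2,\dots]\simeq\MWR$.
\end{lem}

\begin{proof}
By the universal property of Thom spectra~\cite{QZ1}, a commutative map
is a null-homotopy of the map from $S^\rho\wedge\MUR$ to the Picard
spectrum of $E$.  The Real orientation is a null-homotopy over
$\Sigma^\infty\CP$.  The remaining Schubert cells have dimensions
$k\rho$ with $k\ge2$, so the obstructions to extending it lie in
$\pi^{C_2}_{k\rho-1}E=0$.

By Wilson's theorem~\cite{Wi}, $H_*\cW$ is polynomial on even classes.
The subalgebra generated by $\tilde H_*\CP$ is a retract, since it maps
isomorphically to $H_*BU$.  So $H_*MW$ is polynomial over $H_*MU$, and
hence $\pi_*MW$ is polynomial over $\pi_*MU$.  By Hill and
Hopkins~\cite{HHW}, $\MUR\wedge\cW_+\simeq\MUR\wedge\MWR$ is a wedge of
spectra $S^{k\rho}\wedge\MUR$.  Its retract $\MWR$ is therefore
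strongly even.  Refining the $y_i$ gives the stated map.  It is an
underlying equivalence of strongly even spectra, and so an
equivalence~\cite[Lemma~3.4]{HM}.
\end{proof}

By the Slice Theorem of~\cite{HHR}, the commutative ring
$(N_{C_2}^G\MWR)_{(2)}$ is pure.  So is its module localization
\[
\mathcal R=D^{-1}(N_{C_2}^G\MWR)_{(2)}.
\]
The criterion of Hill and Hopkins~\cite{HH} says that $\mathcal R$ is
also the localization in commutative rings, provided every norm
$N_H^G\operatorname{res}_HD$ divides a power of $D$.  In our case it is
a unit times $D^{[G:H]}$.  For $H\supseteq C_2$ this is the double
coset formula.  For $H$ trivial one also uses
$N_e^{C_2}t_m=\pm\bar t_m^{\,2}$, which holds by strong evenness.

The class $D$ is invertible in the cofree ring $E$.  So
Lemma~\ref{lem:mw} gives a map of equivariant commutative rings
$\mathcal R\to E$.  The ring $\pi^e_*\mathcal R$ is polynomial over $A$
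on orbits $G\cdot s_i$.  After subtracting from $s_i$ its image in
$\pi_*^eE=A$, we have
\[
\pi^e_*\mathcal R=A[G\cdot s_1,G\cdot s_2,\dots],\qquad s_i\mapsto0.
\]

\subsection{The quotient}
As in~\cite[\S2.4]{HHR}, the refinements $\bar s_i$ define a map of
associative rings to $\mathcal R$ from the twisted monoid ring
$\mathcal S=N_{C_2}^G\bigl(\bigwedge_iS^0[\bar s_i]\bigr)$.

\begin{lem}\label{lem:quot}
There is an equivalence $\mathcal R\wedge_{\mathcal S}S^0\simeq E$.
\end{lem}

\begin{proof}
The $\bar s_i$ vanish in $E$, by strong evenness.  Each $S^0[\bar s_i]$
is a free associative ring and $\mathcal R\to E$ is a commutative map,
so $\mathcal S\to E$ factors through the augmentation.  This gives a
map $\mathcal R\wedge_{\mathcal S}S^0\to E$, which is an underlying
equivalence.  We show that the geometric fixed points $\Phi^H$ of both
sides vanish for $H\ne e$.

The classes $2,v_1,\dots,v_h$ and the conjugates of the $s_i$ generate
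the unit ideal of $\pi^e_{2*}\mathcal R=\pi^{C_2}_{*\rho}\mathcal R$.
Since $\Phi^{C_2}BP_{\mathbb R}=H\F_2$, the classes $2$ and $\bar v_k$
vanish in $\Phi^{C_2}\mathcal R$.  So the
$\Phi^{C_2}(\gamma^j\bar s_i)$ generate the unit ideal there.  The norm
gives a ring map $\Phi^{C_2}\mathcal R\to\Phi^H\mathcal R$.  Hence the
classes $\Phi^HN_{C_2}^H(\gamma^j\bar s_i)$, with $\gamma^j$ running
over $G/H$, generate the unit ideal of $\pi_*\Phi^H\mathcal R$.  They
vanish in the algebra $\Phi^HE$, and
$\Phi^H(\mathcal R\wedge_{\mathcal S}S^0)$ is their iterated cofiber.
Both spectra are therefore contractible.
\end{proof}

\begin{prop}\label{prop:pure}
The spectrum $E$ is pure.
\end{prop}

\begin{proof}
Maps in the homotopy category between $k$-slices of pure spectra are
the same as equivariant maps on $\pi^e_k$.  Indeed, the double coset
formula reduces this to $\pi_0^H\HZ=\Z_{(2)}$, since any two multiples
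of $\rho_H$ of the same dimension are isomorphic.

By Lemma~\ref{lem:quot}, $E$ is the realization of the bar construction
$X_\bullet=\mathcal R\wedge\mathcal S^{\wedge\bullet}$.  Each term is
pure, as $\mathcal S$ is a wedge of cells $G_+\wedge_HS^{j\rho_H}$ with
$H\neq e$.  The complex $\pi^e_*X_\bullet\to A$ is the tensor product
of $A$ with the bar resolution of $\Z$ over
$\Z[G\cdot s_1,G\cdot s_2,\dots]$, so it has an equivariant
contraction.  By the first paragraph, the chain complex of slices
$P^k_kX_\bullet$ is chain homotopy equivalent to a single slice: zero
if $k$ is odd, and otherwise the pure slice refining the monomials of
degree $k$ in $A$.  The spectral sequence of a simplicial spectrum
identifies $|P^k_kX_\bullet|$ with that slice.

Now $|P_{k+1}X_\bullet|$ is slice $\ge k+1$.  The spectrum
$|P^kX_\bullet|$ is slice $\le k$, being a filtered colimit of finite
extensions of the $|P^j_jX_\bullet|$ with $j\le k$.  So the
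$|P^kX_\bullet|$ form the slice tower of $E$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.  The Cell Lemma
of~\cite{HHR} applies to any pure spectrum, so we also have

\begin{cor}
The fixed point spectrum $E^G$ is an $E_\infty$ ring with $\pi_iE^G=0$
for $-4<i<0$.\qed
\end{cor}

\subsection{The two examples}
We return to Example~\ref{eg:main}.  For $G=C_2$ the ring $E$ is
strongly even and Landweber exact, and $A=\Z_{(2)}[v_1,\dots,v_m^{\pm1}]$.
By the Real Landweber exact functor theorem of~\cite{HM} it represents
\[
X\mapsto(\MUR)_\star(X)\otimes_{MU_{2*}}
\Z_{(2)}[v_1,\dots,v_{m-1},v_m^{\pm1}].
\]
So Real Johnson--Wilson theory has a commutative form, with norms, at
every height.

For $G=C_8$ and $m=1$ we obtain a commutative ring of height $4$, with
the gap of~\cite{HHR}, whose underlying homotopy is the Laurent ring
\[
\Z_{(2)}[t^{\pm1},(\gamma t)^{\pm1},(\gamma^2t)^{\pm1},
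(\gamma^3t)^{\pm1}],\qquad|t|=2,\quad\gamma^4t=-t.
\]

\end{document}
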